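\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{hypV}{Hypothesis (V)}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Subpolynomial bounds for Selmer groups and class groups]{Subpolynomial bounds for Selmer groups and for torsion in class groups from Vojta's inequality}
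\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the Jacobian of a curve of genus $g$ over a number field $F$ of degree $d$, and let $R$ be the product of the primes which ramify in $F$ or lie below a prime of bad reduction. Descent bounds the Mordell--Weil rank of $J$ by a multiple of $\log R$. The obstacle to doing better is the $\ell$-torsion conjecture, which predicts that the $\ell$-torsion in the class group of a number field of given degree is smaller than any power of the discriminant.

We deduce the $\ell$-torsion conjecture, for every $\ell$ and every degree, from the simplest case of Vojta's height inequality over $\Q$. It follows that the $\ell$-Selmer group of $J$ has order $O(R^\eps)$ and that the rank is $o(\log R)$. More generally, we show that only $O(R^\eps)$ number fields of given degree are unramified outside $R$. This also gives the discriminant multiplicity conjecture, and the upper bound in the weak Malle conjecture for every finite group. A proof of Vojta's inequality has been announced, but we keep it as an explicit hypothesis.

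The argument uses reduction theory for lattices and invariant differential forms on subvarieties of high powers of $\GL_n/S_n$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a curve $X$ of genus $g\geq 2$ over a number field $F$ of degree $d$, and let $r$ be the Mordell--Weil rank of its Jacobian. Katz, Rabinoff, and Zureick-Brown \cite{KRZB} bounded $\#X(F)$ in terms of $g$ and $d$ when $r\leq g-3$. A bound $c(g)^{1+r}$ is now known for every $r$ \cite{DGH,Kuh,YYZ}. The rank itself is poorly understood. Descent compares it with torsion in the class groups of certain number fields, and there the known bounds are powers of the discriminant, while the expected ones are smaller than any power.

We obtain the expected bounds from the following statement.

\begin{hypV}
Let $Y$ be a smooth, projective, geometrically connected variety over $\Q$, with canonical divisor $K_Y$ and an ample divisor $A$, and let $\eps>0$. There exist a proper Zariski closed subset $Z\subset Y$ and a constant $C$ such that
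\[ h_{K_Y}(P)\leq \eps\,h_A(P)+C \qquad\text{for all } P\in Y(\Q)\setminus Z. \]
\end{hypV}

This is the case of Vojta's Main Conjecture \cite[Conjecture~3.4.3]{Voj87} in which the field is $\Q$ and the divisor is empty. It is equally a case of the truncated form of the conjecture \cite{Voj98}. An effective truncated Vojta inequality has recently been announced by OpenAI. We know of it through its use in \cite{Sko}, and we have not checked its proof or its exact scope. We therefore list (V) among the assumptions of each theorem that needs it. No other unproved statement is used.

Vojta's conjecture implies the Bombieri--Lang conjecture, and hence a bound for $\#X(F)$ depending only on $g$ and $d$ \cite{CHM,Pac}. As far as we know, it has not been shown before to constrain ranks or class groups. It says nothing directly about an abelian variety, whose canonical class is trivial.

For an abelian variety $J/F$, let $R(J/F)$ be the product of the rational primes which ramify in $F$ or lie below a prime of bad reduction of $J$.

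\begin{theorem}\label{T:selmer}
Assume \textup{(V)}. Let $d,g\geq1$ and $\ell\geq2$ be integers, and let $\eps>0$. For every number field $F$ of degree $d$ and every abelian variety $J/F$ of dimension $g$, we have
\[ \#\Sel_\ell(J/F)\leq C(g,d,\ell,\eps)\,R(J/F)^\eps . \]
In particular,
\[ \rank J(F)\leq \eps\log R(J/F)+C(g,d,\eps). \]
\end{theorem}

Classical descent gives $\rank J(F)=O(\log R(J/F))$ (see \cite{OT}), and to our knowledge this order of growth had not been improved even for general elliptic curves over $\Q$. Mestre \cite{Mes} saved a factor $\log\log R$ by assuming the Birch--Swinnerton-Dyer conjecture together with analytic properties of the $L$-function, including the Riemann hypothesis. His argument does not bound the Selmer group. Theorem~\ref{T:selmer} also bounds the $\ell$-torsion in the Tate--Shafarevich group.

Our second result is the $\ell$-torsion conjecture of Brumer--Silverman \cite{BS}, Duke \cite{Duk}, and Zhang \cite{Zha}. We write $\Delta_F$ for the absolute value of the discriminant.

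\begin{theorem}\label{T:class}
Assume \textup{(V)}. Let $d\geq1$ and $\ell\geq2$ be integers, and let $\eps>0$. For every number field $F$ of degree $d$, we have
\[ \#\Cl(F)[\ell]\leq C(d,\ell,\eps)\,\Delta_F^{\,\eps}. \]
\end{theorem}

The class number bound gives the exponent $\frac12+\eps$. Even with the generalized Riemann hypothesis, the method of Ellenberg and Venkatesh \cite{EV07} lowers this only by $1/(2\ell(d-1))$. See \cite{HV,BSTTTZ} for other power savings. The conjecture was known in situations governed by genus theory, notably when $\ell$ is prime and the Galois closure of $F$ has $\ell$-power degree \cite{KW}.

Both theorems come from a quantitative form of Hermite's finiteness theorem. For a finite set $S$ of primes, put $R_S=\prod_{p\in S}p$.

\begin{theorem}\label{T:hermite}
Assume \textup{(V)}. Let $n\geq1$ be an integer, and let $\eps>0$. For every finite set $S$ of primes, the number of isomorphism classes of \'etale $\Q$-algebras of degree $n$ which are unramified at all primes outside $S$ is at most $C(n,\eps)\,R_S^{\,\eps}$.
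\end{theorem}

In particular there are $O_{n,\eps}(\Delta^\eps)$ number fields of degree $n$ and discriminant $\pm\Delta$. This is the discriminant multiplicity conjecture. That it implies the $\ell$-torsion conjecture is well known (see \cite{Duk,PTW}).

Theorem~\ref{T:hermite} also counts fields with a prescribed Galois group. For a transitive subgroup $G\subset S_n$ with $n\geq2$, let $a(G)$ be the minimum of $n-\#\{\text{cycles of }\sigma\}$ over the elements $\sigma\neq1$ of $G$.

\begin{theorem}\label{T:malle}
Assume \textup{(V)}. Let $F$ be a number field, let $G\subset S_n$ be as above, and let $\eps>0$. The number of extensions $L/F$ of degree $n$ with Galois group $G$ and with relative discriminant of norm at most $T$ is at most $C(F,n,\eps)\,T^{1/a(G)+\eps}$.
\end{theorem}

This is the upper bound conjectured by Malle \cite{Mal}. It was known for special classes of groups, such as nilpotent groups in their regular representation \cite{KM}. Alberts \cite{Alb} derived it for solvable groups from the $\ell$-torsion conjecture. Summing over $G$, one finds $O(T^{1+\eps})$ fields of degree $n$ and discriminant at most $T$. The exponent obtained by Lemke Oliver and Thorne \cite{LOT}, following \cite{EV06,Cou}, is a multiple of $(\log n)^2$.

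\begin{remark}
Our constants are not explicit, and we obtain no rate in the estimate $o(\log R)$. In particular we do not decide whether ranks are bounded. Selmer groups are unbounded, so that question is out of reach of any argument that goes through their size.
\end{remark}

\subsection{Overview of the proofs}

The closest precedent is a paper of McKinnon \cite{McK}. He applied Vojta's conjecture to a blowup of the square of a variety, concluded that rational points repel one another, and then counted them by the pigeonhole principle. The use of blowups in this way goes back to Vojta and Silverman \cite{Sil}. Repulsion was applied to class groups by Helfgott and Venkatesh \cite{HV}. From Caporaso, Harris, and Mazur \cite{CHM} we take the idea that on a high power of a variety, a small gain from each factor outweighs a fixed loss. The analogy between counting fields and counting rational points is developed by Ellenberg, Satriano, and Zureick-Brown \cite{ESZB}.

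The usual difficulty in such arguments is the exceptional set $Z$, about which nothing is known. We avoid it by working on a homogeneous space. Its invariant forms restrict to every subvariety, and they give the same estimate there as on the whole space. The steps are these.

\begin{enumerate}
\item An \'etale algebra of degree $n$, together with a basis of its ring of integers, is a rational point of $V=\GL_n/S_n$. For a reduced basis, its height is $O(\log\Delta)$.

\item Call a set of such points a \emph{cluster} if any two differ, at each finite place, by an invertible integral matrix, and at the real place by a matrix within $\Delta^{-\delta}$ of the identity. For small $\delta$, the algebras unramified outside $S$ fall into $O(R_S^{\,\eps})$ clusters (Proposition~\ref{P:partition} and Section~\ref{S:fields}).

\item Let $W\subset V^m$ be any subvariety in which $m$-tuples from clusters are dense, and let $k=\dim W$. We wedge $k$ invariant $1$-forms to obtain a volume form on $W$. Modulo at most $n^2+1$ directions, each of these $1$-forms is integral at the finite places and has size $O(\Delta^{-\delta})$ at the real place. So the tuples have log canonical height at least $(\delta k-c)\log\Delta$, where $c$ is independent of $m$ and $W$.

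\item The members of a cluster have a common denominator. Hence (V) bounds the same height by $c'\log\Delta$, where $c'$ is also independent of $m$ and $W$. This bounds $k$ (Proposition~\ref{P:dimension}).

\item A subvariety of $V^m$ of dimension less than $m$ cannot contain the $m$th power of a large finite set. So clusters have bounded size (Theorem~\ref{T:cluster}).
\end{enumerate}

\subsection{Organization of paper}

Section~\ref{S:heights} contains the general estimates for heights and differentials, including our only use of (V). In Section~\ref{S:algebras} we introduce $V$ and divide algebras into clusters. The size of a cluster is bounded in Section~\ref{S:clusters}. The four theorems above are deduced in Section~\ref{S:bounds}.

\section{Heights and differential forms}\label{S:heights}

This section shows that the differential of an algebraic function is bounded wherever the function is, provided that norms are measured on a suitable compactification.

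\subsection{General notation}

The following symbols keep their meaning throughout.
\smallskip

\begin{tabular}{ll}
$v$ & A place of $\Q$, either a prime $p$ or $\infty$.\\
$\C_v$ & The completion of an algebraic closure of $\Q_v$.\\
$|\cdot|_v$ & The usual absolute value on $\C_v$, so that $|p|_p=1/p$.\\
$\sO_{\C_p}$ & The valuation ring of $\C_p$.\\
$|B|_v$ & The largest absolute value of an entry of the matrix $B$.\\
$h$ & The logarithmic Weil height on $\PP^N(\Q)\supset\A^N(\Q)$.
\end{tabular}
\smallskip

An \emph{adelic constant} is a family of real numbers $c_v\geq1$ with $c_v=1$ for all but finitely many $v$. Our reference for heights is \cite[Chapter~2]{BG}.

\subsection{Metrized vector bundles}

Let $\sE$ be a vector bundle on a projective variety $Y/\Q$. A \emph{metric} on $\sE$ consists of a continuous Hermitian metric over $Y(\C)$ and a vector bundle extending $\sE$ on a flat projective $\Z$-model of $Y$. Metrics exist, since a twist of $\sE$ by a very ample line bundle is pulled back from a Grassmannian. A metric gives a norm $\|\cdot\|_v$ on the fiber of $\sE$ at each point of $Y(\C_v)$, which is ultrametric when $v$ is finite. We use three standard properties.

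\begin{enumerate}
\item[(M1)] Pullbacks and exterior powers inherit metrics, and $\|x_1\wedge\dots\wedge x_k\|_v\leq\prod_j\|x_j\|_v$.
\item[(M2)] The operator norms of a homomorphism of metrized vector bundles on $Y$ are bounded, at all points, by an adelic constant.
\item[(M3)] Let $\mathcal L$ be a metrized line bundle. For $P\in Y(\Q)$ and any nonzero vector $s$ in the fiber at $P$, we have $h_{\mathcal L}(P)=-\sum_v\log\|s\|_v+O(1)$.
\end{enumerate}

\begin{lemma}\label{L:wedge}
Let $t\leq k$, and let $x_1,\dots,x_k$ be vectors in the fiber of a metrized vector bundle at a $\C_v$-point. Suppose that
\[ x_j=\sum_{a=1}^t\gamma_{ja}y_a+z_j,\qquad |\gamma_{ja}|_v\leq1,\quad \|y_a\|_v\leq cH,\quad \|z_j\|_v\leq c\eta, \]
where $0<\eta\leq1\leq H$. If $v$ is finite, then
\[ \|x_1\wedge\dots\wedge x_k\|_v\leq c^kH^t\eta^{k-t}. \]
If $v=\infty$, the same holds with an additional factor $(t+1)^k$.
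\end{lemma}

\begin{proof}
Expand the product into $(t+1)^k$ terms. A term in which some $y_a$ is repeated is zero. Each other term involves $s\leq t$ of the $y_a$, so by (M1) its norm is at most $c^kH^s\eta^{k-s}\leq c^kH^t\eta^{k-t}$.
\end{proof}

\subsection{Differentials of algebraic functions}\label{S:diff}

Let $W\subset\A^N$ be a geometrically integral closed subvariety over $\Q$ of positive dimension, and let $\overline W$ be its closure in $\PP^N$. By a \emph{good model} of $W$ we mean a smooth projective variety $Y$ with a birational morphism $\rho\colon Y\to\overline W$, such that the reduced inverse image $D$ of the hyperplane at infinity has simple normal crossings. We then put
\[ U=Y\setminus D=\rho^{-1}(W),\qquad \sE=\Omega^1_Y(\log D), \]
and we fix a metric on $\sE$. The top exterior power of $\sE$ is $\sO(K_Y+D)$.

Let $W'\to W$ be a finite \'etale cover, not necessarily connected, and put $U'=U\times_WW'$. Then $U'$ is smooth, and its components correspond bijectively to the irreducible components of $W'$. The cotangent space of $U'$ at a point $Q\in U'(\C_v)$ is the fiber of $\sE$ at the image of $Q$, and so it carries a norm.

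\begin{proposition}\label{P:diff}
Let $\Phi$ be a finite set, each member of which is a rational function on an irreducible component of $W'$. There exist a good model of $W$ and an adelic constant $(c_v)$ such that
\[ \|d\phi(Q)\|_v\leq c_v\max\{1,|\phi(Q)|_v\}^2 \]
for every $\phi\in\Phi$, every place $v$, and every $\C_v$-point $Q$ of the corresponding component of $U'$ at which $\phi$ is regular.
\end{proposition}

\begin{proof}
Each $\phi\in\Phi$ lies in a finite extension $F'$ of $\Q(W)$, the function field of its component. Let $\sum_{j=0}^e a_jT^j$ be its characteristic polynomial over $\Q(W)$. By Hironaka's theorem, there is a good model $Y$ on which each of the finitely many rational maps $[a_0:\dots:a_e]$ is a morphism to $\PP^e$.

Fix $\phi$, and let $\pi\colon Y'\to Y$ be the normalization of $Y$ in $F'$. Then $Y'$ is projective, and $\pi^{-1}(U)$ is the component of $U'$ in question. The closed subset of $Y'\times\PP^1$ defined by $\sum_j a_j\,s^jt^{e-j}=0$ is finite over $Y'$, because this binary form is nonzero at every point of $Y'$. It contains the closure of the graph of $\phi$. That closure is therefore finite and birational over the normal variety $Y'$, so $\phi$ extends to a morphism $Y'\to\PP^1$.

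Over $\pi^{-1}(U)$, the differential of $\phi$ is a homomorphism
\begin{equation}\label{E:dphi}
\phi^*\Omega^1_{\PP^1}\longrightarrow\pi^*\sE .
\end{equation}
Let $D'$ be a prime divisor of $Y'$ above $D$. Near its generic point, a local equation $x$ of $D$ has the form $uy^f$, where $y$ is a local equation of $D'$, $u$ is a unit, and $f\geq1$. Thus $dx/x=f\,dy/y+du/u$. As the characteristic is zero, it follows that $\pi^*\sE=\Omega^1_{Y'}(\log D')$ at this generic point, and this sheaf contains $\Omega^1_{Y'}$. Hence \eqref{E:dphi} is regular in codimension one. Both sheaves are locally free and $Y'$ is normal, so \eqref{E:dphi} is regular on all of $Y'$.

For the standard metric on $\Omega^1_{\PP^1}\cong\sO(-2)$, the norm of $dz$ at the point $z$ is $\max\{1,|z|_v\}^2$, up to a bounded factor when $v=\infty$. The proposition now follows from (M2).
\end{proof}

\subsection{The log canonical height}

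What matters in the next lemma is that the coefficient $2$ does not depend on $W$.

\begin{lemma}\label{L:vojta}
Assume \textup{(V)}, and let $Y$ be a good model of $W$. There exist a dense open subset $U_0\subset U$ and a constant $C$ such that
\[ h_{K_Y+D}(P)\leq 2h(\rho(P))+C\qquad\text{for all }P\in U_0(\Q). \]
\end{lemma}

\begin{proof}
Let $H$ be the pullback to $Y$ of the hyperplane at infinity, so that $h_H=h\circ\rho+O(1)$. The divisor $H-D$ is effective and is supported on $D$. Therefore $h_D\leq h_H+O(1)$ on $U(\Q)$.

Since $\rho$ is birational, $H$ is big. So $aH\sim A+E$ for some integer $a\geq1$, some ample $A$, and some effective $E$. Away from $E$ we have $h_A\leq a\,h_H+O(1)$. Applying (V) with $\eps=1/a$ gives $h_{K_Y}\leq h_H+O(1)$ outside a proper closed subset. Add the bounds for $h_D$ and $h_{K_Y}$.
\end{proof}

\section{Based algebras}\label{S:algebras}

Here we attach rational points to \'etale algebras, and we sort the algebras into a small number of classes whose points are adelically close. We fix an integer $n\geq2$. In this section all implied constants depend only on $n$, and (V) is not used.

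\subsection{The variety of based algebras}\label{S:V}

The group $S_n$ acts freely on $\GL_n$ by permuting columns. Let
\[ V=\GL_n/S_n . \]
This is a smooth affine variety over $\Q$ of dimension $n^2$, and $\GL_n\to V$ is finite \'etale. The group $\GL_n$ acts on $V$ from the left. (One can view $V$ as the \'etale locus in the moduli space of based algebras studied in \cite{Poo}.)

If $B$ denotes the matrix of coordinate functions on $\GL_n$, then the Maurer--Cartan matrix
\[ \theta=dB\cdot B^{-1} \]
is invariant under right multiplication by constant matrices. Its $n^2$ entries therefore descend to $1$-forms on $V$. They form a basis of the cotangent space at every point.

A \emph{based algebra} is an \'etale $\Q$-algebra $L$ of degree $n$ together with a $\Z$-basis $b_1,\dots,b_n$ of its maximal order $\sO_L$. Let $\tau_1,\dots,\tau_n$ be the homomorphisms $L\to\overline\Q$. The Galois group permutes the columns of the invertible matrix $(\tau_k(b_j))_{j,k}$, so this matrix defines a point $x\in V(\Q)$. The rows span a $\Q$-subalgebra of $\overline\Q{}^n$ isomorphic to $L$. Hence nonisomorphic algebras give distinct points.

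The points $B\in\GL_n(\C_v)$ above $x$ are the analogous matrices formed from the homomorphisms $L\to\C_v$, taken in any order. With $\Delta=\Delta_L$, they satisfy $(\det B)^2=\pm\Delta$. In particular, at a prime $p$ we have
\begin{equation}\label{E:padic}
|B|_p\leq1,\qquad |B^{-1}|_p\leq|\Delta|_p^{-1/2}.
\end{equation}
We call $x$ a \emph{small point of discriminant $\Delta$} if it comes from a based algebra with $\Delta_L=\Delta$, and its lifts $B\in\GL_n(\C)$ satisfy
\begin{equation}\label{E:small}
|B|_\infty\leq n2^{n^2+1}\Delta^{1/2}.
\end{equation}
By Cramer's rule, these lifts also satisfy $|B^{-1}|_\infty=O(\Delta^{(n-2)/2})$.

Choose generators $f_1,\dots,f_N$ of the $\Q$-algebra $\Q[\GL_n]^{S_n}$. After scaling them, we can find positive integers $a$ and $b$ such that each $(\det B)^{2a}f_j$ is a polynomial of degree at most $b$ in the entries of $B$, with integer coefficients. We use the $f_j$ to embed $V$ as a closed subvariety of $\A^N$, and we put $\beta=\max\{a,b/2\}$. This number depends only on $n$.

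\begin{lemma}\label{L:height}
If $x_1,\dots,x_m$ are small points of the same discriminant $\Delta$, then the point $(x_1,\dots,x_m)\in\A^{Nm}(\Q)$ has height at most $\beta\log\Delta+O(1)$.
\end{lemma}

\begin{proof}
Each number $\Delta^af_j(x_i)$ is both rational and an algebraic integer, and it is $O(\Delta^{b/2})$ by \eqref{E:small}. These integers, together with $\Delta^a$, are projective coordinates of the point.
\end{proof}

\subsection{Reduced bases}

We need a version of Hermite's reduction for the supremum norm. Its triangular shape will let us compare lattices whose successive minima are of very different sizes.

\begin{lemma}\label{L:reduction}
Every lattice $\Lambda\subset\R^n$ has a basis which forms the rows of a matrix
\[ E=N_-\,A\,N_+\,\Pi \]
with the following properties.
\begin{enumerate}
\item $\Pi$ is a permutation matrix.
\item $N_-$ and $N_+$ are lower and upper triangular unipotent matrices, and $|N_\pm|_\infty\leq1$.
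\item $A=\diag(a_1,\dots,a_n)$, where $|a_j|\leq2|a_{j+1}|$ for $j<n$, and $|a_1|$ is the least supremum norm of a nonzero vector of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the dimension, the case of dimension one being clear. Let $e_1\in\Lambda$ be a nonzero vector of least norm; it is primitive. After permuting coordinates, we may write $e_1=a_1(1,w)$ with $|w|_\infty\leq1$. Project $\Lambda$ along $e_1$ to the hyperplane where the first coordinate is zero. After a permutation of the remaining coordinates, the image has a basis $e_2',\dots,e_n'$ with matrix $N_-'A'N_+'$ of the required kind. Lift $e_j'$ to $e_j=e_j'+t_je_1\in\Lambda$ with $|t_j|\leq\frac12$. The basis $e_1,\dots,e_n$ has matrix
\[ \begin{pmatrix}1&0\\ t&N_-'\end{pmatrix}
\begin{pmatrix}a_1&0\\0&A'\end{pmatrix}
\begin{pmatrix}1&w\\0&N_+'\end{pmatrix}. \]
Finally, $|a_1|\leq|e_2|_\infty\leq|a_2|+\frac12|a_1|$, so $|a_1|\leq2|a_2|$.
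\end{proof}

\subsection{Clusters}

\begin{definition}\label{D:cluster}
Let $\delta>0$. A \emph{$\delta$-cluster} is a set $\Sigma\subset V(\Q)$ of small points, all of the same discriminant $\Delta$, such that any two points $x,x'\in\Sigma$ satisfy the following conditions.
\begin{enumerate}
\item For every prime $p$, there exists $g\in\GL_n(\sO_{\C_p})$ with $x'=gx$.
\item There exists $g\in\GL_n(\C)$ with $x'=gx$ and $|g-1|_\infty\leq\Delta^{-\delta}$.
\end{enumerate}
\end{definition}

In (2) we have $\lvert\det g\rvert=1$, because the two discriminants agree. So the entries of both $g$ and $g^{-1}$ are $O(1)$.

\begin{proposition}\label{P:partition}
Let $\mathcal F$ be a set of \'etale $\Q$-algebras of degree $n$ which are unramified outside $S$. Suppose that for each $p\in S$, the isomorphism class of $L\otimes\Q_p$ is the same for all $L\in\mathcal F$. Then these algebras have the same $\Delta_L=\Delta$. They can be given bases so that, for every $\delta>0$, the resulting subset of $V(\Q)$ is a union of
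\[ O\big(\Delta^{\delta n^2}(1+\log\Delta)^n\big) \]
$\delta$-clusters.
\end{proposition}

\begin{proof}
The first assertion holds because the discriminant is computed locally. Condition (1) of Definition~\ref{D:cluster} holds for any choice of bases. Indeed, if $p\notin S$, then the lifts $B,B'$ of two points lie in $\GL_n(\sO_{\C_p})$ by \eqref{E:padic}, and we take $g=B'B^{-1}$. If $p\in S$, then an isomorphism $L\otimes\Q_p\cong L'\otimes\Q_p$ identifies the maximal orders, and we take for $g\in\GL_n(\Z_p)$ the change of basis.

For $L\in\mathcal F$, identify $L\otimes\R$ with $\R^{r_1}\times\C^{r_2}$, and identify the latter with $\R^n$ by taking real and imaginary parts. Give $\sO_L$ a basis as in Lemma~\ref{L:reduction}. A nonzero algebraic integer has a conjugate of absolute value at least $1$, so $|a_1|\geq\frac12$. Moreover, $\prod_j|a_j|=2^{-r_2}\Delta^{1/2}$. It follows that
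\begin{equation}\label{E:aj}
2^{-n}\leq|a_j|\leq2^{n^2}\Delta^{1/2}\qquad(1\leq j\leq n).
\end{equation}
One lift of the associated point of $V(\Q)$ is $B=EC$, where the matrix $C$ depends only on the signature. We have $|B|_\infty\leq2|E|_\infty\leq2n\max_j|a_j|$, so the point is small.

Let $0<\eta\leq1$. Divide $\mathcal F$ into classes on which the signature, the matrix $\Pi$, and the signs of the $a_j$ are constant, and on which the entries of $N_\pm$ and the numbers $\log|a_j|$ vary by at most $\eta$. By \eqref{E:aj}, we need only $O(\eta^{-n^2}(1+\log\Delta)^n)$ classes. If $L$ and $L'$ lie in the same class, then
\[ g=B'B^{-1}=E'E^{-1}=N_-'\cdot(A'A^{-1})\cdot(A\,N_+'N_+^{-1}A^{-1})\cdot N_-^{-1}. \]
Here $A'A^{-1}=1+O(\eta)$. The matrix $N_+'N_+^{-1}-1$ is strictly upper triangular, with entries $O(\eta)$. Conjugation by $A$ multiplies its $(j,k)$ entry by $a_j/a_k$, and $|a_j/a_k|\leq2^n$ when $j<k$. So the third factor is also $1+O(\eta)$. Therefore
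\[ g=N_-'N_-^{-1}+O(\eta)=1+O(\eta). \]
Taking $\eta$ to be a sufficiently small constant multiple of $\Delta^{-\delta}$ gives condition (2).
\end{proof}

\section{Bounding the size of a cluster}\label{S:clusters}

We now prove that clusters have bounded size (Theorem~\ref{T:cluster}). Throughout, $n\geq2$ and $\delta>0$ are fixed. For $m\geq1$, let
\[ \sT_m=\bigcup_\Sigma\Sigma^m\subset V^m(\Q), \]
where $\Sigma$ runs over the $\delta$-clusters of all discriminants.

\subsection{The dimension of the set of clustered tuples}

\begin{proposition}\label{P:dimension}
Assume \textup{(V)}. For every $m\geq1$, the Zariski closure of $\sT_m$ in $V^m$ has dimension at most
\[ k_0=n^2+1+\frac{n^3+2\beta}{\delta}. \]
\end{proposition}

\begin{proof}
Suppose that the closure has an irreducible component $W$ of dimension $k>k_0$. The set $\sT_m\cap W$ is dense in $W$. In particular $W$ has a smooth rational point, so it is geometrically integral. We regard $W$ as a closed subvariety of $\A^{Nm}$. In this proof, implied constants may depend on $W$ and on the choices made below, but not on the tuple under consideration.

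Let $W'$ be the inverse image of $W$ in $\GL_n^m$, which is a finite \'etale cover of $W$. On $W'$ we have the coordinate matrices $B_1,\dots,B_m$, and we put
\[ g_i=B_iB_1^{-1}. \]
Let $\phi_1,\dots,\phi_M$ be the entries of the matrices $g_i-1$. Let $\Phi$ consist of the following functions on each irreducible component of $W'$:
\begin{itemize}
\item the entries of $B_1$;
\item the functions $\phi_a$;
\item the ratios $\phi_a/\phi_b$, for those $b$ such that $\phi_b$ is not identically zero on the component.
\end{itemize}
Choose a good model $\rho\colon Y\to\overline W$ and an adelic constant $(c_v)$ as in Proposition~\ref{P:diff}. We use the notation $D$, $U$, $U'$ of Section~\ref{S:diff}.

Let $\theta_i$ be the pullback to $U$ of the matrix $\theta$ on the $i$th factor of $V^m$. The entries of $\theta_1,\dots,\theta_m$ span the cotangent space at the generic point of $U$. So we can choose $k$ of them whose exterior product $\omega$ is not identically zero. This is a section of $\sO(K_Y+D)$ over $U$, defined over $\Q$. Differentiating $B_i=g_iB_1$ gives the identity
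\begin{equation}\label{E:MC}
\theta_i=g_i\,\theta_1\,g_i^{-1}+dg_i\cdot g_i^{-1}
\end{equation}
on $U'$.

Let $U_0$ be the open set of Lemma~\ref{L:vojta}. Shrink it so that $\rho|_{U_0}$ is an open immersion, $\omega$ has no zero on $U_0$, and $\rho(U_0)$ misses the diagonal $x_1=\dots=x_m$. The last condition can be met because $k>n^2$. Let $P\in U_0(\Q)$ be a point with $\rho(P)=(x_1,\dots,x_m)\in\sT_m$, and let $\Delta$ be the common discriminant of the $x_i$. We estimate $\|\omega(P)\|_v$ at each place. Since $\omega$ is defined on $U$, we are free to use a different lift of $P$ to $U'(\C_v)$ for each $v$.

\smallskip\noindent\emph{The finite places.}
Choose a lift $B_1\in\GL_n(\C_p)$ of $x_1$. By Definition~\ref{D:cluster}(1), it extends to a lift $Q\in U'(\C_p)$ of $P$ such that every $g_i(Q)$ lies in $\GL_n(\sO_{\C_p})$. By \eqref{E:padic} and Proposition~\ref{P:diff}, all entries of $dB_1$ and $dg_i$ have norm at most $c_p$ at $Q$. Hence the entries of $\theta_1$ have norm at most $c_p|\Delta|_p^{-1/2}$. By \eqref{E:MC}, each entry of each $\theta_i$ is an $\sO_{\C_p}$-linear combination of the $n^2$ entries of $\theta_1$, plus a vector of norm at most $c_p$. Lemma~\ref{L:wedge}, with $t=n^2$ and $\eta=1$, gives
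\begin{equation}\label{E:finite}
\|\omega(P)\|_p\leq c_p^k\,|\Delta|_p^{-n^2/2}.
\end{equation}

\smallskip\noindent\emph{The real place.}
Put $\eta=\Delta^{-\delta}\leq1$. By Definition~\ref{D:cluster}(2), there is a lift $Q\in U'(\C)$ of $P$ with $|\phi_a(Q)|\leq\eta$ for all $a$. The matrices $g_i(Q)^{\pm1}$ have entries $O(1)$. By \eqref{E:small} and Proposition~\ref{P:diff}, the entries of $dB_1$ have norm $O(\Delta)$ at $Q$. Since $|B_1^{-1}|_\infty=O(\Delta^{(n-2)/2})$, those of $\theta_1$ have norm $O(\Delta^{n/2})$.

Choose $b$ such that $|\phi_b(Q)|$ is maximal. The $x_i$ are not all equal, so $\phi_b(Q)\neq0$. The functions $\psi_a=\phi_a/\phi_b$ on the component containing $Q$ therefore belong to $\Phi$. They are regular at $Q$, and $|\psi_a(Q)|\leq1$. By Proposition~\ref{P:diff}, both $d\phi_b$ and $d\psi_a$ have norm $O(1)$ at $Q$. Hence in the identity
\[ d\phi_a=\psi_a\,d\phi_b+\phi_b\,d\psi_a, \]
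the last term has norm $O(\eta)$. The entries of $dg_i$ are among the $d\phi_a$. So by \eqref{E:MC}, each entry of each $\theta_i$ is a linear combination, with coefficients $O(1)$, of $d\phi_b$ and the $n^2$ entries of $\theta_1$, plus a vector of norm $O(\eta)$. We rescale these $n^2+1$ vectors by a constant and apply Lemma~\ref{L:wedge} with $t=n^2+1$ and $H=\Delta^{n/2}$. This gives
\begin{equation}\label{E:real}
\|\omega(P)\|_\infty=O\big(\Delta^{n(n^2+1)/2}\,\Delta^{-\delta(k-n^2-1)}\big).
\end{equation}

\smallskip\noindent\emph{Comparison of the heights.}
We have $\prod_p|\Delta|_p^{-1}=\Delta$, and $\frac12(n^3+n^2+n)\leq n^3$ for $n\geq2$. So \eqref{E:finite}, \eqref{E:real}, and (M3) yield
\[ h_{K_Y+D}(P)\geq\big(\delta(k-n^2-1)-n^3\big)\log\Delta-O(1). \]
On the other hand, Lemmas~\ref{L:vojta} and~\ref{L:height} yield
\[ h_{K_Y+D}(P)\leq2\beta\log\Delta+O(1). \]
As $k>k_0$, the coefficient of $\log\Delta$ in the lower bound exceeds $2\beta$. Thus $\Delta$ is bounded. By Lemma~\ref{L:height}, the set $\sT_m\cap\rho(U_0)$ has bounded height, and so it is finite. But this set is dense in $W$, and $\dim W>0$. This is a contradiction.
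\end{proof}

\begin{remark}
The gain in \eqref{E:real} is proportional to $\dim W$. So our theorems would still follow if the coefficient $2$ in Lemma~\ref{L:vojta} were replaced by any function of $\dim W$ which is $o(\dim W)$.
\end{remark}

\subsection{Powers of finite sets}

The next lemma is a form of the Schwartz--Zippel lemma.

\begin{lemma}\label{L:grid}
Let $Z\subset(\A^N)^m$ be a closed subset of dimension less than $m$. There exists a constant $c$ such that every set $\Sigma\subset\Q^N$ with $\Sigma^m\subset Z$ has at most $c$ elements.
\end{lemma}

\begin{proof}
By the theory of the Hilbert polynomial, there is a constant $c$ such that for every $t\geq1$, the polynomials of degree at most $mt$ restrict to a space of functions on $Z$ of dimension at most $ct^{m-1}$. Let $\Sigma_0\subset\Sigma$ have $t$ elements. Every function $\Sigma_0\to\Q$ is the restriction of a polynomial of degree less than $t$. Taking products, every function $\Sigma_0^m\to\Q$ is the restriction of a polynomial of degree at most $mt$. Hence $t^m\leq ct^{m-1}$.
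\end{proof}

\begin{theorem}\label{T:cluster}
Assume \textup{(V)}. There exists a constant $M(n,\delta)$ such that every $\delta$-cluster has at most $M(n,\delta)$ elements.
\end{theorem}

\begin{proof}
Take $m=\lfloor k_0\rfloor+1$, and let $Z$ be the closure of $\sT_m$. It depends only on $n$ and $\delta$, and it contains $\Sigma^m$ for every $\delta$-cluster $\Sigma$. By Proposition~\ref{P:dimension} we have $\dim Z<m$, so Lemma~\ref{L:grid} applies.
\end{proof}

\section{Subpolynomial bounds}\label{S:bounds}

We assume (V) for the whole of this section.

\subsection{Bounds on number fields}\label{S:fields}

\begin{proof}[Proof of Theorem~\ref{T:hermite}]
We may suppose that $n\geq2$. For each $p$ there are finitely many \'etale $\Q_p$-algebras of degree $n$. If $p>n$, they are all tamely ramified. The tame Galois group has two topological generators, so there are then at most $(n!)^2$ of them, and their discriminants have valuation less than $n$. Hence there is a constant $c=c(n)$ which bounds, for all $p$, both the number of these algebras and the valuations of their discriminants.

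Take one representative of each isomorphism class to be counted. Sort the representatives by the isomorphism classes of their completions at the primes in $S$. This produces at most $c^{\#S}$ families $\mathcal F$ as in Proposition~\ref{P:partition}, and in each of them $\Delta\leq R_S^{\,c}$. Distinct representatives give distinct points of $V(\Q)$. By Proposition~\ref{P:partition} and Theorem~\ref{T:cluster}, their total number is
\[ O_n\Big(M(n,\delta)\;c^{\#S}\,R_S^{\,c\delta n^2}\,(1+\log R_S)^n\Big). \]
Take $\delta=\eps/(3cn^2)$. We have $c\leq p^{\eps/3}$ for all but finitely many $p$, so $c^{\#S}=O_{n,\eps}(R_S^{\,\eps/3})$. The logarithmic factor is also $O_{n,\eps}(R_S^{\,\eps/3})$.
\end{proof}

To pass to a base field $F$ of degree $d$, note that an \'etale $\Q$-algebra $L$ of degree $dn$ has at most $d^{dn}$ structures of $F$-algebra. Indeed, $L$ is a product of at most $dn$ fields, and $F$ has at most $d$ embeddings into each.

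\begin{proof}[Proof of Theorem~\ref{T:malle}]
Let $L/F$ be one of the extensions to be counted, with relative discriminant $\mathfrak d$. Let $p\nmid n!\,\Delta_F$ be a prime which ramifies in $L$. Some prime $\mathfrak p\mid p$ of $F$ ramifies in $L$, and it is tamely ramified in the Galois closure. If $\sigma\in G$ generates an inertia group above $\mathfrak p$, then
\[ v_{\mathfrak p}(\mathfrak d)=n-\#\{\text{cycles of }\sigma\}\geq a(G). \]
So $p^{a(G)}$ divides the norm of $\mathfrak d$. It follows that the product $R$ of the primes ramified in $L$ is at most $n!\,\Delta_F\,T^{1/a(G)}$. By Theorem~\ref{T:hermite} in degree $dn$, where $d=[F:\Q]$, each value of $R$ accounts for $O(R^\eps)$ extensions. Summing over $R$ gives the result.
\end{proof}

\subsection{Bounds on class groups and Selmer groups}

Let $G_{F,S}$ denote the Galois group of the maximal extension of $F$ which is unramified at the finite primes not above $S$.

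\begin{theorem}\label{T:cohomology}
Let $d,n\geq1$ be integers, and let $\eps>0$. Let $F$ be a number field of degree $d$, let $S$ be a finite set of primes containing those which ramify in $F$, and let $\Lambda$ be a discrete $G_{F,S}$-module of order $n$. Then
\[ \#H^1(G_{F,S},\Lambda)\leq C(d,n,\eps)\,R_S^{\,\eps}. \]
\end{theorem}

\begin{proof}
A continuous cocycle $\xi$ defines an action $\sigma*\lambda=\xi(\sigma)+\sigma\lambda$ of $G_{F,S}$ on the set $\Lambda$. This action determines $\xi$, since $\xi(\sigma)=\sigma*0$. At most $n!$ actions on $\Lambda$ lie in a given isomorphism class of $G_{F,S}$-sets. These classes correspond to \'etale $F$-algebras of degree $n$ which are unramified at the finite primes not above $S$. Such an algebra is an \'etale $\Q$-algebra of degree $dn$ unramified outside $S$, equipped with one of at most $d^{dn}$ structures of $F$-algebra. Now apply Theorem~\ref{T:hermite}.
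\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:class}]
Let $S$ be the set of primes dividing $\Delta_F$, so that $R_S\leq\Delta_F$. The groups $\Cl(F)[\ell]$ and $\Hom(\Cl(F),\Z/\ell\Z)$ have the same order. By class field theory, the second embeds in $H^1(G_{F,S},\Z/\ell\Z)$, which is bounded by Theorem~\ref{T:cohomology}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:selmer}]
Let $S$ be the set of primes dividing $\ell\,R(J/F)$. The Galois module $J[\ell]$ has order $\ell^{2g}$. At the finite primes not above $S$, this module is unramified, and so are all Selmer classes (see \cite[Section~C.4]{HS}). Thus
\[ \Sel_\ell(J/F)\subset H^1(G_{F,S},J[\ell]), \]
and Theorem~\ref{T:cohomology} gives the first assertion. The second follows on taking logarithms in
\[ 2^{\rank J(F)}\leq\#\big(J(F)/2J(F)\big)\leq\#\Sel_2(J/F).\qedhere \]
\end{proof}

\end{document}
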